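# Rank methods cannot prove superpolynomial circuit lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efremenko, Garg, Oliveira and Wigderson proved that linear rank methods cannot give strong lower bounds on tensor rank or Waring rank. They asked for unconditional barriers for other models and for nonlinear maps. We prove such a barrier for general arithmetic circuits.

Let $\Phi$ be any polynomial map of degree $k$ from $n$-variate forms of degree $d$ to matrices of any size. Then $\Phi$ attains a $1-\varepsilon$ fraction of its maximum rank on a form computed by an algebraic branching program of width $O(nd^8k^2/\varepsilon^2)$. In particular, rank methods cannot cross the chasm at depth three or four. We prove analogous barriers for noncommutative and multilinear circuits, and for formulas of polylogarithmic degree. We also show that, up to a factor $O(\log n)^d$, every linear rank method for order-$d$ tensors is simulated by an ordinary flattening with unequal side lengths.

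## 1. Introduction

We work over $\mathbb C$. Vector spaces are finite-dimensional, logarithms are binary, and $n\ge2$. Let $\mathrm{Sym}^d$ be the space of degree-$d$ forms in $n$ variables. Let $\mathrm{Ten}^d=(\mathbb C^n)^{\otimes d}$, viewed as the space of homogeneous noncommutative polynomials or of set-multilinear polynomials. For a matrix-valued map $\Phi$, put
$$\rho(\Phi)=\max_f\operatorname{rank}\Phi(f).$$

A **rank proof** of degree $k$ and gap $\varepsilon$ that $f$ lies outside a class $\mathcal C$ is a matrix-valued polynomial map $\Phi$, of degree at most $k$ in the coefficients of its argument, such that
$$\operatorname{rank}\Phi(g)<(1-\varepsilon)\operatorname{rank}\Phi(f)\qquad\text{for all }g\in\mathcal C.$$
The matrices may have any size, and $\Phi$ need not be explicit.

The rank methods of [EGOW] use a linear map $L$ that has rank at most $r$ on a set of "simple" polynomials. They conclude that $f$ needs at least $\operatorname{rank}L(f)/r$ simple summands. After giving up a factor 2 in the bound, this is a rank proof of degree 1 and gap $1/2$. Partial derivatives, shifted partial derivatives, Koszul and Young flattenings, and the lopsided flattenings of [LST21] are all linear maps of this kind.

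### Previous results

**Barriers for all linear maps.** By [EGOW], rank methods cannot prove a tensor rank bound above $2^dn^{\lfloor d/2\rfloor}$, and there is a similar limit for Waring rank. These results were sharpened and extended in [GMOW], and are explained geometrically by cactus varieties [Gał, Buc]. For $d=3$, Lovitz [Lov] proved the essentially optimal limit $2n-2+2/(n+1)$. For circuits, barriers of this kind exclude only lower bounds above roughly $n^{d/2}$.

**Barriers for particular maps.** For stronger models, barriers were known for specific measures:

- coefficient matrices under variable partitions ([RY]; see [Kush] for multilinear branching programs);
- shifted partial derivatives [FLMS, ELSW];
- lopsided flattenings [TLS, LST22].

**Nonlinear maps.** Kothari, Moitra and Wein [KMW] proved a limit $C(k)n$ for a class of degree-$k$ flattenings of $n\times n\times n$ tensors. Doležálek and Michałek [DM] showed that quadratic maps can evade the cactus obstruction. The algebraic natural proofs barrier [FSV, GKSS] applies to general circuits, but it is conditional.

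### New results

Throughout, $\Phi$ is an arbitrary matrix-valued polynomial map of degree at most $k$, where $k\ge1$, and $0<\varepsilon<1$. An *algebraic branching program* (ABP) of width $w$ is a product $M_1\cdots M_d$ of matrices of linear forms whose inner dimensions are at most $w$.

**Theorem 1 (branching programs, hence circuits).** For every $\Phi$ on $\mathrm{Sym}^d$, some form $g$ with an ABP of width at most
$$10^5\,n\,d^8\,\lceil k^2/\varepsilon^2\rceil$$
satisfies $\operatorname{rank}\Phi(g)\ge(1-\varepsilon)\rho(\Phi)$.

Thus no rank proof with $k/\varepsilon\le\mathrm{poly}(n,d)$ gives a superpolynomial lower bound on circuit size, ABP size or determinantal complexity. This holds for every target polynomial, explicit or not. Inhomogeneous polynomials are covered by adding a homogenizing variable.

**Theorem 2 (noncommutative and multilinear circuits).** For every $\Phi$ on $\mathrm{Ten}^d$, some $g$ with a homogeneous noncommutative circuit of size $\mathrm{poly}(n,d,k,1/\varepsilon)$ satisfies $\operatorname{rank}\Phi(g)\ge(1-\varepsilon)\rho(\Phi)$. The same holds for set-multilinear circuits. It also holds for syntactically multilinear circuits when $\Phi$ is defined on multilinear polynomials.

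**Theorem 3 (formulas).** Put $N=\max(nd,16)$. For every $\Phi$ on $\mathrm{Sym}^d$, some $g$ with a homogeneous formula of size
$$\lceil k^2/\varepsilon^2\rceil\cdot N^{O(1+\log d/\log\log N)}$$
satisfies $\operatorname{rank}\Phi(g)\ge(1-\varepsilon)\rho(\Phi)$. The second factor is polynomial in $n$ when $d\le(\log n)^{O(1)}$.

Theorem 3 rests on a structure theorem. For $g\in\mathbb C^{n_1}\otimes\cdots\otimes\mathbb C^{n_d}$ and $I\subseteq[d]$, let $\mathrm{Flat}_I(g)$ be the usual flattening. It has $p=\prod_{i\in I}n_i$ rows and $q=\prod_{i\notin I}n_i$ columns.

**Theorem 4 (every linear rank method contains a flattening).** Let $L$ be a linear map from $V_1\otimes\cdots\otimes V_d$ to matrices, where $\dim V_i\le n$. Put $\lambda=6\lceil\log n\rceil+3$. There are powers of two $n_i\le n$, a set $I\subseteq[d]$, an integer $M$, linear maps $\varphi_i:\mathbb C^{n_i}\to V_i$, and matrices $B,C$ such that
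$$B\cdot L\big((\varphi_1\otimes\cdots\otimes\varphi_d)g\big)\cdot C=\mathrm{Flat}_I(g)\otimes \mathrm{Id}_M\qquad\text{for all }g,$$
and
$$M\min(p,q)\ge\rho(L)/\lambda^d.$$

Suppose a set of simple tensors is closed under linear maps in each factor. If $L$ has rank at most $r$ on this set, then the flattening has rank at most $r/M$ on it. So the flattening proves, for a suitable tensor, a lower bound within a factor $\lambda^d$ of any bound that $L$ proves.

Nonlinear maps are handled by a general reduction to linear ones. A *cone* is a nonempty subset of a vector space closed under scalar multiplication. Write $X^{+t}$ for the set of sums of $t$ elements of $X$.

**Definition.** Let $0<\gamma\le1$. A cone $X\subseteq W$ is **$\gamma$-dense** if, for every linear map $L$ from $W$ to matrices, some $x\in X$ has $\operatorname{rank}L(x)\ge\gamma\rho(L)$.

**Theorem 5 (amplification).** Let $X\subseteq W$ be $\gamma$-dense, and put $t=16\lceil2/\gamma\rceil\lceil k^2/\varepsilon^2\rceil$. For every $\Phi$ on $W$, some $x\in X^{+t}$ has $\operatorname{rank}\Phi(x)\ge(1-\varepsilon)\rho(\Phi)$.

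For example, Lovitz's bound shows that rank-one $n\times n\times n$ tensors are $1/(2n)$-dense. Hence no rank proof of degree $k$ and gap $\varepsilon$ shows that a tensor has rank above $64n\lceil k^2/\varepsilon^2\rceil$.

These theorems answer the first two open problems of [EGOW, §6], which ask for barriers for low-degree nonlinear maps and for further models. In the language of that paper we obtain the following.

**Corollary 6 (the chasm).** Let $S$ be any cone spanning $\mathrm{Sym}^d$, and let $c_S(f)$ be the least number of elements of $S$ that sum to $f$. Put $w=1024\,nd^8$. Every nonzero linear map $L$ satisfies
$$\frac{\rho(L)}{\max_{g\in S}\operatorname{rank}L(g)}\ \le\ 3\max\{c_S(f): f\text{ has an ABP of width }w\}.$$
If $S$ consists of the products of forms of degree at most $t$, the right side is at most $3w^{\lceil d/t\rceil-1}=(nd)^{O(d/t)}$.

For depth-four circuits of this shape, shifted partial derivatives prove bounds $n^{\Omega(d/t)}$ in suitable parameter ranges [FLMS]. Depth reduction [AV, Tav] would turn a bound $(nd)^{\omega(d/t)}$ into a superpolynomial circuit lower bound. Corollary 6 shows that no linear map achieves this.

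Likewise, polynomial-width ABPs have depth-three circuits of size $(nd)^{O(\sqrt d)}$ [GKKS]. So the depth-three programme of [EGOW, §5] cannot go beyond that size.

### Scope

**The models cannot be weakened much.** Rank proofs do give superpolynomial bounds for noncommutative ABPs [Nis], multilinear formulas [Raz], and constant-depth circuits [LST21]. Compare Theorems 1, 2 and 3, respectively.

**Polynomial dependence on $k$ is necessary.** ABPs of width $w$ are parametrized by a degree-$d$ map in at most $k=ndw^2$ parameters. If $\Delta=\dim\mathrm{Sym}^d\ge3(d+1)k$, then $\binom{\Delta+k}{k}>\binom{dk+k}{k}$. Hence some nonzero polynomial of degree at most $k$ vanishes on all these ABPs. It is a $1\times1$ rank proof. A gap is also necessary, because every polynomial is the determinant of an affine matrix.

**Families of maps.** ABPs of a given width form an irreducible family. A generic one therefore satisfies Theorem 1 for all $\Phi$ in any given finite family at once. This covers random restrictions and partitions. Our theorems do not cover arguments that choose $\Phi$ from a continuous family after seeing the circuit.

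**Recent lower bounds.** Superpolynomial lower bounds for general circuits, and exponential ones for noncommutative circuits, have recently been announced; see [NC] and the references in its §1.1. We do not use them. Theorems 1 and 2 show that such bounds cannot have rank proofs with $k/\varepsilon$ polynomial.

### The main idea

Suppose $L$ has small rank on all products $g\otimes h$ across a cut of the tensor factors. Up to a small error, $L(g\otimes h)$ is then a sum $P(g)Q(h)+P'(h)Q'(g)$. This decomposition is almost unique, so it barely changes when the cut moves by one factor. We move the cut step by step until its two sides have changed places. Each summand then factors in both orders, which forces it to have small rank everywhere.

The sweep is inspired by the discrete continuity argument behind the full-rank polynomial of Raz and Yehudayoff [RY]. The initial decomposition is the bilinear case of the one in [EGOW].

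## 2. Pencils and covers

A **pencil** on $W$ is a linear map $L:W\to\mathrm{Hom}(E,F)$. Given subspaces $E_0\subseteq E$ and $F_0\subseteq F$, **trimming** $L$ to $(E_0,F_0)$ means passing to the induced pencil $W\to\mathrm{Hom}(E_0,F/F_0)$. The **cost** of the trimming is $\operatorname{codim}E_0+\dim F_0$.

A trimming never raises a rank, and lowers it by at most the cost. Successive trimmings compose, and their costs add. A **cover** is a trimming whose result is zero. Thus $\rho(L)$ is at most the cost of any cover. (The least cost of a cover is the noncommutative rank [FR].)

The next lemma is standard. Part (c) goes back to Flanders [Fla].

**Lemma 2.1.** Let $A,B\in\mathrm{Hom}(E,F)$, and let $\bar B:\ker A\to F/\operatorname{im}A$ be induced by $B$.

(a) If $A(t)=A+tB+O(t^2)$ is a polynomial matrix, then $\operatorname{rank}A(t)\ge\operatorname{rank}A+\operatorname{rank}\bar B$ for all small $t\ne0$.

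(b) $\operatorname{rank}\begin{pmatrix}A&B\\0&A\end{pmatrix}=2\operatorname{rank}A+\operatorname{rank}\bar B$.

(c) If $L$ is a pencil and $\operatorname{rank}L(x)=\rho(L)$, then $(\ker L(x),\operatorname{im}L(x))$ is a cover of $L$, of cost $2\rho(L)$.

*Proof.* Choose bases in which $A=\mathrm{diag}(\mathrm{Id},0)$. Then $\bar B$ is the block $B_{22}$.

For (a), the Schur complement of the upper left block of $A(t)$ is $t(B_{22}+O(t))$. For (b), use the two identity blocks to clear $B_{11},B_{12},B_{21}$. For (c), apply (a) to $L(x)+tL(y)$ for each $y$. ∎

## 3. Amplification

The first lemma is the familiar greedy argument for matrix spaces; compare [BJP].

**Lemma 3.1.** If $X$ is $\gamma$-dense, then $X^{+t}$ is $\frac12(1-e^{-2\gamma t})$-dense. In particular, it is $\frac25$-dense when $t\ge1/\gamma$.

*Proof.* Fix a pencil $L$. Let $r_t$ be its maximum rank on $X^{+t}$, attained at $x$. Put $\delta_t=\max(0,\rho(L)-2r_t)$.

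Trimming to $(\ker L(x),\operatorname{im}L(x))$ gives a pencil $\bar L$ with $\rho(\bar L)\ge\delta_t$. Some $y\in X$ has $\operatorname{rank}\bar L(y)\ge\gamma\delta_t$. Lemma 2.1(a) gives $r_{t+1}\ge r_t+\gamma\delta_t$, so $\delta_{t+1}\le e^{-2\gamma}\delta_t$. The claim follows from $\delta_0=\rho(L)$. ∎

The greedy argument stops at $1/2$. To pass this point, and to treat nonlinear maps, we evaluate on nilpotent matrices.

**Lemma 3.2.** Let $Y\subseteq W$ be $\beta$-dense, with $\beta\le1/2$. For every $m\ge1$,
$$\max_{x\in Y^{+m}}\operatorname{rank}\Phi(x)\ \ge\ (2\beta)^m\Big(1-\frac{k}{\sqrt m}\Big)\rho(\Phi).$$

*Proof.* Fix $f$ with $\operatorname{rank}\Phi(f)=\rho:=\rho(\Phi)$. For any matrix-valued polynomial map $\Psi$ on $W$, define
$$(T\Psi)(x)=\begin{pmatrix}\Psi(x)&\partial_f\Psi(x)\\0&\Psi(x)\end{pmatrix},$$
where $\partial_f$ is the derivative in direction $f$.

Fix $x$, and let $D(v):\ker\Psi(x)\to\operatorname{coker}\Psi(x)$ be induced by $\partial_v\Psi(x)$. Since $D$ is a pencil, some $y\in Y$ has $\operatorname{rank}D(y)\ge\beta\operatorname{rank}D(f)$. By Lemma 2.1(a), (b) and $2\beta\le1$, for small $t\neq0$ we have
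$$\operatorname{rank}\Psi(x+ty)\ \ge\ \operatorname{rank}\Psi(x)+\beta\operatorname{rank}D(f)\ \ge\ \beta\operatorname{rank}(T\Psi)(x).$$
Start at $x=0$ and apply this to $\Psi=T^{m-1}\Phi,\dots,T\Phi,\Phi$ in turn. This gives
$$\max_{x\in Y^{+m}}\operatorname{rank}\Phi(x)\ge\beta^m\operatorname{rank}(T^m\Phi)(0).\tag{1}$$

Let $J_i$ act as $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ on the $i$-th factor of $(\mathbb C^2)^{\otimes m}$, and put $J=\sum_iJ_i$. Then $\prod_i(1+J_i\partial_f)=\exp(J\partial_f)$. So if $P(z)=\Phi(zf)=\sum_jP_jz^j$, then
$$(T^m\Phi)(0)=\sum_jJ^j\otimes P_j.$$
This is the matrix obtained from $P(z)$ by substituting $J$ for $z$.

The Smith normal form of $P$ over $\mathbb C[z]$ has $\rho$ nonzero diagonal entries. Their product divides a nonzero $\rho\times\rho$ minor of $P$. Hence their orders of vanishing $a_1,\dots,a_\rho$ at $0$ sum to at most $k\rho$. Substituting $J$ takes unimodular matrices to invertible ones. Since $J$ is nilpotent,
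$$\operatorname{rank}(T^m\Phi)(0)=\sum_i\operatorname{rank}J^{a_i}\ge\rho\,(2^m-k\dim\ker J).$$

Finally, $J$ is the raising operator of the $\mathfrak{sl}_2$-module $(\mathbb C^2)^{\otimes m}$. The dimension of its kernel is the number of irreducible summands, which is $\binom m{\lfloor m/2\rfloor}\le2^m/\sqrt m$. Substitute this into (1). ∎

**Proof of Theorem 5.** By Lemma 3.1, $Y=X^{+\lceil2/\gamma\rceil}$ is $\beta$-dense with $2\beta=1-e^{-4}$. Apply Lemma 3.2 to linear maps, with $m=16$. Since $\frac34(1-e^{-4})^{16}>\frac12$, the cone $Y^{+16}$ is $\frac12$-dense. Now apply Lemma 3.2 to this cone and to $\Phi$, with $\beta=\frac12$ and $m=\lceil k^2/\varepsilon^2\rceil$. ∎

The next lemma is needed only for Theorem 3.

**Lemma 3.3.** If each $X_i\subseteq W_i$ is $\gamma$-dense, then $X_1\times\cdots\times X_s$ is $\gamma/4$-dense in $\bigoplus_iW_i$.

*Proof.* Start with a pencil $L_0$ on $\bigoplus_iW_i$. At step $i$, choose $x_i\in X_i$ with
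$$r_i:=\operatorname{rank}L_{i-1}(x_i)\ge\gamma\rho(L_{i-1}|_{W_i}).$$
Trim $L_{i-1}$ to the kernel and image of $L_{i-1}(x_i)$. By Lemma 2.1(c), a further trimming of cost at most $2r_i/\gamma$ makes the pencil vanish on $W_i$. Call the result $L_i$.

Since $L_s=0$, we have $\rho(L_0)\le(4/\gamma)\sum_ir_i$. On the other hand, Lemma 2.1(a) and downward induction on $i$ show that $L_{i-1}$ has rank at least $r_i+\dots+r_s$ on some linear combination of $x_i,\dots,x_s$. Take $i=1$. ∎

## 4. Sweeping a cut

Consider pencils on a tensor product $\bigotimes_iV_i$. For a set $I$ of indices, put $V_I=\bigotimes_{i\in I}V_i$. A **product across $I$** is a tensor $g\otimes h$ with $g\in V_I$ and $h\in V_{I^c}$.

A pencil $L$ is **$I$-factored of width $r$** if
$$L(g\otimes h)=P(g)Q(h)\qquad(g\in V_I,\ h\in V_{I^c})$$
for pencils $P:V_I\to\mathrm{Hom}(\mathbb C^r,F)$ and $Q:V_{I^c}\to\mathrm{Hom}(E,\mathbb C^r)$. The order matters: an $I^c$-factored pencil has the form $P'(h)Q'(g)$. Trimming preserves these properties, and widths add under sums.

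**Lemma 4.1 (splitting).** Suppose $L$ has rank at most $r$ on all products across $I$. After a trimming of cost at most $2r$, we have $L=A+B$, where $A$ is $I$-factored and $B$ is $I^c$-factored, both of width $r$.

*Proof.* Choose a product $g_0\otimes h_0$ of maximum rank among products. Choose bases with $L(g_0\otimes h_0)=\mathrm{diag}(\mathrm{Id},0)$, and write $L$ in corresponding blocks $L_{ij}$.

At $(g_0+sg)\otimes(h_0+th)$, for small $s,t$, maximality gives $L_{22}=L_{21}L_{11}^{-1}L_{12}$. At $s=t=0$, the blocks $L_{21},L_{12}$ vanish and $L_{11}=\mathrm{Id}$. Comparing coefficients of $st$ gives
$$L_{22}(g\otimes h)=L_{21}(g\otimes h_0)L_{12}(g_0\otimes h)+L_{21}(g_0\otimes h)L_{12}(g\otimes h_0).$$
The block $L_{22}$ is a trimming of cost at most $2r$. ∎

**Lemma 4.2 (exchange).** Suppose $L$ is both $I$-factored and $I^c$-factored of width $r$. Then it has a cover with $\operatorname{codim}E_0\le r$ and $\dim F_0\le r$.

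*Proof.* Write $L(g\otimes h)=P(g)Q(h)=P'(h)Q'(g)$. Choose $h_0$ maximizing $\operatorname{rank}Q(h_0)$. Put $E_0=\ker Q(h_0)$ and $F_0=\operatorname{im}P'(h_0)$.

Let $e\in E_0$. By Lemma 2.1(c), for each $h$ there is $e'\in E$ with $Q(h)e=Q(h_0)e'$. Hence
$$L(g\otimes h)e=P(g)Q(h_0)e'=P'(h_0)Q'(g)e'\in F_0.$$
Products span the tensor space, so $(E_0,F_0)$ is a cover. ∎

A **sweep** of length $m\geq1$ is a sequence of index sets $I_0,\dots,I_m$ in which each step removes at most one index and adds at most one index. Every index that is removed or added must have $\dim V_i\le n$.

**Lemma 4.3 (sweeping).** Suppose $L$ has rank at most $r$ on all products across each set of a sweep $I_0,\dots,I_m$. After a trimming of cost at most $8nmr$, we have $L=A+B$, where

- $A$ is both $I_0$-factored and $I_m$-factored, of width $r$;
- $B$ is both $I_0^c$-factored and $I_m^c$-factored, of width $r$.

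*Proof.* Apply Lemma 4.1 to $I_0,\dots,I_m$ in turn. At total cost at most $2(m+1)r$, we obtain simultaneous decompositions $L=A_j+B_j$. Here $A_j$ is $I_j$-factored and $B_j$ is $I_j^c$-factored, both of width $r$.

Moving one factor of dimension at most $n$ across a cut multiplies the width by at most $n$. Indeed, for $v=\sum_av_ae_a$,
$$P(g)Q(v\otimes h)=\sum_a\big(v_aP(g)\big)Q(e_a\otimes h),\qquad P(g\otimes v)Q(h)=\sum_aP(g\otimes e_a)\big(v_aQ(h)\big).$$

Put $U=I_j\cup I_{j+1}$ and consider the pencil
$$A_j-A_{j+1}=B_{j+1}-B_j.$$
The left side is $U$-factored of width $2nr$. The right side is $U^c$-factored of width $2nr$. By Lemma 4.2, a trimming of cost at most $4nr$ makes this pencil zero.

Do this for $j=0,\dots,m-1$, trimming all the pencils together. Afterwards $A_0=\dots=A_m$ and $B_0=\dots=B_m$. The total cost is at most $2(m+1)r+4nmr\le8nmr$. ∎

**Proposition 4.4.** Assume the hypotheses of Lemma 4.3.

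(a) If $I_m=I_0^c$, then $\rho(L)\le12nmr$.

(b) Suppose the factors are $V_0,V_1,\dots,V_{d+1}$, with $\dim V_0,\dim V_{d+1}\le w$. Suppose $I_0=\{0\}\cup I$ and $I_m=\{0\}\cup I'$, where $I\sqcup I'=[d]$. Then $\rho(L)\le(8nm+4w)r$.

*Proof.* Take $A,B$ from Lemma 4.3.

(a) By Lemma 4.2, each of $A,B$ has a cover of cost at most $2r$. So $\rho(L)\le(8nm+4)r$.

(b) For basis vectors $e_a\in V_0$ and $e_b\in V_{d+1}$, and for $g\in V_I$ and $h\in V_{I'}$, we have
$$A(e_a\otimes g\otimes h\otimes e_b)=P(e_a\otimes g)Q(h\otimes e_b)=P'(e_a\otimes h)Q'(g\otimes e_b).$$
Let $\tilde A(g\otimes h)$ be the block matrix with this matrix in position $(a,b)$. Stack the left factors vertically and the right factors horizontally. This shows that $\tilde A$ is both $I$-factored and $I'$-factored, still of width $r$. By Lemma 4.2, it has a cover $(\tilde E,\tilde F)$ with $\operatorname{codim}\tilde E\le r$ and $\dim\tilde F\le r$.

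Let $\iota_b$ be the inclusion of $E$ as the $b$-th block, and let $\pi_a$ be the projection onto the $a$-th copy of $F$. Then
$$\Big(\bigcap_b\iota_b^{-1}\tilde E,\ \sum_a\pi_a\tilde F\Big)$$
is a cover of $A$ of cost at most $2wr$. The same argument applies to $B$, with the roles of $V_0$ and $V_{d+1}$ exchanged. ∎

In part (b), the coefficient of $w$ is an absolute constant. This is what keeps the width polynomial in the next section.

## 5. Branching programs

Let $\mathcal M(a,b,d)$ be the space of $a\times b$ matrices with entries in $\mathrm{Sym}^d$. Its elements with ABPs of width $w$ form a cone. A sum of $t$ such elements has an ABP of width $tw$, obtained by running the programs in parallel.

**Proposition 5.1.** Suppose $d\le2^\ell$, $w\ge8nd$, and $a,b\le w$. Then ABPs of width $125^\ell w$ are $\frac13$-dense in $\mathcal M(a,b,d)$.

*Proof.* We use induction on $\ell$. If $d=1$, every element is an ABP. So let $d\ge2$, and put $d_1=\lfloor d/2\rfloor$ and $d_2=\lceil d/2\rceil$.

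Let $X$ be the cone of matrices $gh^{\mathsf T}$, where $g$ and $h$ are columns of forms whose degrees are $d_1$ and $d_2$, in either order. Pull a given pencil back along the surjective multiplication map
$$\mathbb C^a\otimes(\mathbb C^n)^{\otimes d}\otimes\mathbb C^b\longrightarrow\mathcal M(a,b,d).$$
Slide the interval $[1,d_1]$ one position at a time to $[d_1+1,2d_1]$. If $d$ is odd, then add $d$. Adjoining the index $0$ to every set gives a sweep of length $d_2$ of the kind in Proposition 4.4(b).

All products across the sets of this sweep map into $X$. Since $8nd_2+4w\le5w$, the cone $X$ is $1/(5w)$-dense. By Lemma 3.1, $X^{+5w}$ is $\frac25$-dense.

Now fix a pencil $L$ on $\mathcal M(a,b,d)$, and take an element of $X^{+5w}$ on which it has rank at least $\frac25\rho(L)$. Group the summands by the degree of $g$. There are at most two groups. One of them is a matrix product $GH$, with inner dimension at most $5w$, such that
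$$\operatorname{rank}L(GH)\ge\rho(L)/5.$$
Both $G$ and $H$ have degree at most $2^{\ell-1}$.

With $H$ fixed, $G\mapsto L(GH)$ is a pencil. Apply the induction hypothesis with $5w$ in place of $w$. It lets us replace $G$ by an ABP of width $5\cdot125^{\ell-1}w$ while keeping a third of the rank. Then fix this new $G$ and replace $H$ in the same way.

Hence ABPs of width $5\cdot125^{\ell-1}w$ are $\frac1{45}$-dense. By Lemma 3.1, sums of 25 of them are $\frac13$-dense, because $e^{-50/45}<\frac13$. These sums have width $125^\ell w$. ∎

**Proof of Theorem 1.** Take $a=b=1$, $w=8nd$ and $\ell=\lceil\log d\rceil$. Since $125^\ell\le(2d)^7$,
$$\text{ABPs of width }1024\,nd^8\text{ are }\tfrac13\text{-dense in }\mathrm{Sym}^d.\tag{2}$$
Theorem 5 multiplies the width by $96\lceil k^2/\varepsilon^2\rceil$, and $96\cdot1024<10^5$. ∎

**Proof of Corollary 6.** By (2), some $f$ with an ABP of width $w$ satisfies
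$$\rho(L)\le3\operatorname{rank}L(f)\le3c_S(f)\max_{g\in S}\operatorname{rank}L(g).$$
For the last assertion, cut the ABP into $\lceil d/t\rceil$ segments of length at most $t$. Then sum over the indices at the cuts. ∎

## 6. Noncommutative circuits

Let $w=4^b$. A $w$-tuple of elements of $\mathrm{Ten}^D$ is **split** if its entries are, in some order, the products $g_ih_j$ with $i,j\in[2^b]$. Here all $g_i$ lie in $\mathrm{Ten}^c$ and all $h_j$ lie in $\mathrm{Ten}^{D-c}$, for some $1\le c<D$. A split tuple is thus built from only $2\sqrt w$ polynomials of lower degree.

**Lemma 6.1.** For $D\ge2$, split tuples are $1/(12n(D+b))$-dense in $(\mathrm{Ten}^D)^w$.

*Proof.* Identify this space with $(\mathbb C^2)^{\otimes2b}\otimes(\mathbb C^n)^{\otimes D}$. Call the first $2b$ factors *bits*, and number the others $1,\dots,D$. Let $H$ be a set of $b$ bits. Consider the sweep
$$H\cup[1,1],\quad H\cup[1,2],\quad\dots,\quad H\cup[1,D-1],\quad H\cup[2,D].$$
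Continue it by exchanging the bits of $H$, one at a time, for the other $b$ bits.

The last set is the complement of the first, and the length is at most $D+b$. Every cut has $b$ bits on each side and divides $[D]$ into a nonempty prefix and a nonempty suffix. So all products across these cuts are split tuples. Apply Proposition 4.4(a). ∎

**Proof of Theorem 2.** Put
$$K=384\,n(d+b)\lceil k^2d^4/\varepsilon^2\rceil,$$
where $b$ is the least positive integer for which $2^b\ge2dK$. Then $K$ and $w=4^b$ are polynomial in $n,d,k,1/\varepsilon$.

We build a homogeneous circuit from the output down. During the construction, its inputs are *placeholders*. Each has a degree $D\ge1$ and an assigned value in $\mathrm{Ten}^D$. Initially there is one placeholder, of degree $d$, whose value maximizes the rank of $\Phi$.

For $D=d,d-1,\dots,2$, do the following. Suppose there are at most $w$ placeholders of degree $D$, and pad them with unused ones to a $w$-tuple. Fix the values of all other placeholders. The matrix $\Phi(\text{output})$ is then a polynomial map of degree at most $kd$ in this tuple.

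Apply Lemma 6.1 and Theorem 5, with error $\varepsilon/d$. They let us replace the tuple by a sum of $K$ split tuples while keeping a $1-\varepsilon/d$ fraction of the current rank. Implement this sum in the circuit. It takes at most $2Kw$ gates and creates $2K\cdot2^b$ placeholders, all of degree less than $D$.

The total number of placeholders ever created is at most $2dK\cdot2^b\le w$. This justifies the supposition at every stage. At the end, all placeholders are linear forms. The circuit has size $O(dKw+nw)$, and its output $g$ satisfies
$$\operatorname{rank}\Phi(g)\ge(1-\varepsilon/d)^{d-1}\rho(\Phi)\ge(1-\varepsilon)\rho(\Phi).$$

To obtain a set-multilinear circuit, make one copy of each gate for each possible starting position in a word. Use the $i$-th variable set in position $i$. This multiplies the size by at most $d$.

For multilinear polynomials in $d$ variables, take $n=2$ and set one variable of each set to $1$. This identifies $\mathrm{Ten}^d$ with the space of multilinear polynomials, and makes the circuit syntactically multilinear. ∎

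## 7. Every pencil contains a flattening

For positive integers $p,q$, define the **weighted cost** of a trimming as
$$p\dim F_0+q\operatorname{codim}E_0.$$
Weighted costs also add under successive trimmings. Let $\nu_{p,q}(L)$ be the least weighted cost of a cover of $L$.

We extract one tensor factor at a time. Let $L$ be a pencil on $V\otimes W$. A pencil $Q$ on $W$ is an **$m$-fold column factor** of $L$ if there are linear maps $\varphi:\mathbb C^m\to V$, $B$ and $C$ with
$$B\,L(\varphi(u)\otimes x)\,C=u\otimes Q(x)\qquad(u\in\mathbb C^m,\ x\in W).$$
On the right, $u$ is a column vector and $\otimes$ is the Kronecker product. An **$m$-fold row factor** is defined in the same way, with $u^{\mathsf T}\otimes Q(x)$ on the right.

For fixed $p,q$, the **value** of a column factor is $\nu_{mp,q}(Q)$, and the value of a row factor is $\nu_{p,mq}(Q)$. A factor of a trimming of $L$ is also a factor of $L$.

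**Lemma 7.1.** Let $\dim V\le n$ and $\ell=\lceil\log n\rceil$. For some $m\in\{1,2,4,\dots,2^\ell\}$, the pencil $L$ has an $m$-fold column or row factor of value at least $\nu_{p,q}(L)/(6\ell+3)$.

*Proof.* Let $\mu$ be the largest value of such a factor. It exists because the values are integers bounded by $p\dim F+q\dim E$. We construct a cover of $L$ of weighted cost at most $(6\ell+3)\mu$. All costs in this proof are weighted.

A *normal form* is an identity
$$L(v\otimes x)=P(v)Q(x)+Q'(x)P'(v)\tag{3}$$
in which $P,Q,P',Q'$ are pencils, the first product passes through a space $A$, and the second passes through a space $A'$. Its *size* is $p\dim A+q\dim A'$.

**Step 1. At cost at most $\mu$, we obtain a normal form of size at most $\mu$.**

For each $v$, the pencil $L_v=L(v\otimes\cdot)$ is a 1-fold factor. So it has a cover of cost at most $\mu$. The triples $(v,E_0,F_0)$ describing such covers form a finite union of algebraic varieties, which maps onto $V$. By generic smoothness, this projection has a holomorphic section $v\mapsto(E_v,F_v)$ near some point $v_0$.

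Write $E=E_0\oplus E_1$ and $F=F_0\oplus F_1$, where $E_0=E_{v_0}$ and $F_0=F_{v_0}$. Let $L_{ij}:E_j\to F_i$ be the blocks of $L$. Near $v_0$, the spaces $E_v$ and $F_v$ are graphs of maps $\alpha(v):E_0\to E_1$ and $\beta(v):F_0\to F_1$ that vanish at $v_0$. The cover condition at $v\otimes x$ reads
$$L_{10}+L_{11}\alpha-\beta L_{00}-\beta L_{01}\alpha=0.$$
Differentiate at $v_0$ in an arbitrary direction $v$. Writing $\dot\alpha,\dot\beta$ for the differentials at $v_0$, we get
$$L_{10}(v\otimes x)=\dot\beta(v)\,L_{00}(v_0\otimes x)-L_{11}(v_0\otimes x)\,\dot\alpha(v).$$
This is a normal form for the trimming $L_{10}$, with $A=F_0$ and $A'=E_1$. Its size equals the cost of the trimming, which is at most $\mu$.

**Step 2. Let $m\in\{2,4,\dots,2^\ell\}$. Given a normal form of size $\delta$, a trimming of cost at most $m\delta+2\mu$ yields a normal form of size at most $2\mu/m$.**

Use the notation of (3), with $E,F$ the current source and target. Choose generic $v_1,\dots,v_m\in V$, so that both of the maps
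$$\mathbf P:A^m\to F,\quad(z_i)\mapsto\sum_iP(v_i)z_i,\qquad\qquad\mathbf P':E\to(A')^m,\quad e\mapsto(P'(v_i)e)_i$$
have the largest possible rank. Let $Z\subseteq A$ be the span of all components $z_i$ of all vectors in $\ker\mathbf P$. The map $(v_1,\dots,v_m)\mapsto\mathbf P$ is a pencil, so Lemma 2.1(c) gives
$$P(v)Z\subseteq\operatorname{im}\mathbf P\qquad\text{for every }v\in V.\tag{4}$$

Since $\ker\mathbf P\subseteq Z^m$, there is a linear map $R:F\to(A/Z)^m$ such that $R\mathbf P$ is the quotient map. Let $\bar Q(x):\ker\mathbf P'\to A/Z$ be induced by $Q(x)$. On $\ker\mathbf P'$, the second term of (3) vanishes for $v=v_i$. Therefore
$$R\,L(v_i\otimes x)\big|_{\ker\mathbf P'}=e_i\otimes\bar Q(x),$$
where $e_i$ is the $i$-th basis vector of $\mathbb C^m$. So $\bar Q$ is an $m$-fold column factor, and $\nu_{mp,q}(\bar Q)\le\mu$.

This means there are subspaces $E_*\subseteq\ker\mathbf P'$ and $Z\subseteq A_*\subseteq A$ such that $Q(W)E_*\subseteq A_*$ and
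$$mp\dim(A_*/Z)+q\dim(\ker\mathbf P'/E_*)\le\mu.$$
Regard the first term of (3) as a map $E_*\to F/\operatorname{im}\mathbf P$. By (4), it is a product of the same form passing through $A_*/Z$. This space has dimension at most $\mu/(mp)$.

Now apply the same argument to the transpose of (3), with the same $v_i$ and with $p,q$ exchanged. Column factors of the transpose are transposes of row factors. We obtain a subspace $F_*\supseteq\operatorname{im}\mathbf P$ with $p\dim(F_*/\operatorname{im}\mathbf P)\le\mu$. As a map $\ker\mathbf P'\to F/F_*$, the second term of (3) is then a product of the same form passing through a space of dimension at most $\mu/(mq)$.

Trim to $(E_*,F_*)$. The new normal form has size at most $2\mu/m$. The cost is at most
$$p\operatorname{rank}\mathbf P+q\operatorname{rank}\mathbf P'+2\mu\le m\delta+2\mu.$$

**Step 3. Iteration.**

Apply Step 2 with $m=2,4,\dots,2^\ell$ in turn. Before the step with $m=2^j$, the size is at most $2\mu/2^{j-1}$. So each step costs at most $6\mu$, and the final size is $\delta\le2\mu/n$.

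Let $v$ range over a basis of $V$, and trim to $\big(\bigcap_v\ker P'(v),\ \sum_v\operatorname{im}P(v)\big)$. This makes the pencil zero, at cost at most $n\delta\le2\mu$. The total cost is at most $\mu+6\ell\mu+2\mu$. ∎

**Proof of Theorem 4.** We may assume $L\ne0$. Start with $L_0=L$ and $p=q=1$. For $i=1,\dots,d$, apply Lemma 7.1 to the pencil $L_{i-1}$ on $V_i\otimes(V_{i+1}\otimes\cdots\otimes V_d)$. Let $L_i$ be the resulting $n_i$-fold factor. If it is a column factor, put $i$ in $I$ and multiply $p$ by $n_i$. Otherwise multiply $q$ by $n_i$.

Each step lowers the current value of $\nu_{p,q}$ by a factor of at most $\lambda$. The last pencil $L_d$ is defined on $\mathbb C$, so it consists of the multiples of one matrix $H$. Let $M=\operatorname{rank}H$. Then
$$M\min(p,q)\ge\nu_{p,q}(L_d)\ge\nu_{1,1}(L)/\lambda^d\ge\rho(L)/\lambda^d.$$

Composing the $d$ factor identities gives
$$B\,L(\varphi_1u_1\otimes\cdots\otimes\varphi_du_d)\,C=\mathrm{Flat}_I(u_1\otimes\cdots\otimes u_d)\otimes H.$$
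Extend this by linearity, and adjust $B,C$ to replace $H$ by $\mathrm{Id}_M$. Since $M>0$, every $\varphi_i$ is injective, so $n_i\le n$. ∎

## 8. Formulas

In this section, the size of a formula is its number of leaves, and leaves may be labelled by linear forms. Requiring single variables at the leaves costs a factor $O(n)$, which does not affect Theorem 3.

We first show that a single flattening has full rank on a small formula. Related constructions appear in [TLS, LST22].

**Lemma 8.1.** Let $n_1,\dots,n_d\le n$ be powers of two, and let $I\subseteq[d]$. Some tensor $g$ with a set-multilinear formula of size at most $dn^4$ has $\operatorname{rank}\mathrm{Flat}_I(g)=\min(p,q)$.

*Proof.* For $J\subseteq[d]$, define its weight as
$$\theta(J)=\sum_{i\in J\cap I}\log n_i-\sum_{i\in J\setminus I}\log n_i.$$
A *block* is a set $J$ together with a list of $2^{|\theta(J)|}$ tensors on the factors in $J$. We require that their flattenings form an invertible matrix when placed side by side (if $\theta(J)\ge0$) or stacked (if $\theta(J)\le0$). Start with the singletons, each with its list of variables.

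Two blocks of weights $a>0$ and $-b<0$ can be merged. Suppose $a\ge b$; the other case is the transpose. Index their lists as $(g_{u,t})$ and $(h_t)$, with $u\in[2^{a-b}]$ and $t\in[2^b]$. The new list is
$$z_u=\sum_tg_{u,t}\otimes h_t.$$
Let $\mathbf G,\mathbf H$ be the invertible matrices of the two blocks. Up to reordering indices, the matrix of the new list is $(\mathbf G\otimes\mathrm{Id})(\mathrm{Id}\otimes\mathbf H)$, which is invertible.

Call $\min(a,b)$ the *price* of the merge, and charge it to every index in the two blocks. If index $i$ has paid a total of $c$, then each formula in its list has $2^c$ leaves from the $i$-th variable set.

We merge in rounds, and stop as soon as no two blocks have opposite signs. At the start of a round, all weights have absolute value at most $h$. Initially $h=\log n$. Call a block *heavy* if its weight exceeds $h/2$ in absolute value, and *light* otherwise. A round has two stages.

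1. Merge heavy positive blocks with heavy negative blocks in pairs, as long as possible. Each price is at most $h$, and each result is light.
2. The remaining heavy blocks have the same sign, say positive. Merge each of them with negative blocks, one at a time, until it becomes light. Its weight stays positive. The prices add up to its decrease in weight, which is at most $h$.

Each index pays at most $2h$ in the round. Afterwards we may halve $h$. Weights are integers, so the process stops. Each index pays at most $4\log n$ in total.

At the end, multiply together one tensor from each list. If all weights are nonnegative, each of these tensors has a flattening of full column rank, and so does their product. If all weights are nonpositive, the same holds for row rank. The formula has at most $dn^4$ leaves. ∎

Combining this with Theorem 4 gives the following.

**Corollary 8.2.** If $\dim V_i\le n$, then set-multilinear formulas of size $dn^4$ are $(6\lceil\log n\rceil+3)^{-d}$-dense in $V_1\otimes\cdots\otimes V_d$.

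**Proof of Theorem 3.** Put $D=\lfloor\log N/\log\log N\rfloor\ge2$. For $c\le d$, let $\sigma(c)$ be the least size for which homogeneous formulas are $\frac13$-dense in each of $\mathrm{Sym}^1,\dots,\mathrm{Sym}^c$. Thus $\sigma(1)=1$. We claim that
$$\sigma(c)\le N^{O(1)}\,\sigma(\lceil c/D\rceil)\qquad(2\le c\le d).\tag{5}$$

Let $L$ be a pencil on $\mathrm{Sym}^c$; smaller degrees are handled in the same way. By (2), some ABP of width $w=N^{O(1)}$ attains rank at least $\rho(L)/3$. Cut it into $D'=\min(D,c)$ nonempty segments, each of degree at most $\lceil c/D\rceil$. Let $U_i$ be the span of the entries of the $i$-th segment, so that $\dim U_i\le w^2$.

The ABP lies in the image of the multiplication map $U_1\otimes\cdots\otimes U_{D'}\to\mathrm{Sym}^c$. Apply Corollary 8.2 to the pullback of $L$. We obtain a set-multilinear formula $\Gamma$ with at most $Dw^8$ leaves, labelled by elements of the $U_i$. On its output, $L$ has rank at least $\rho(L)/(3\Lambda)$, where
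$$\Lambda=(6\lceil\log w^2\rceil+3)^D=N^{O(1)}.$$

Now let each leaf label of $\Gamma$ vary over all forms of its degree. The matrix $L(\text{output})$ is a polynomial map of degree at most $D$ in the tuple of labels. By Lemma 3.3, tuples of homogeneous formulas of size $\sigma(\lceil c/D\rceil)$ are $\frac1{12}$-dense in the space of such tuples. By Theorem 5 with error $\frac12$, we can replace each label by a sum of $O(D^2)$ such formulas and keep half the rank.

Thus homogeneous formulas of size $N^{O(1)}\sigma(\lceil c/D\rceil)$ are $1/(6\Lambda)$-dense. By Lemma 3.1, sums of $6\Lambda$ of them are $\frac25$-dense. This proves (5).

The recursion has $\lceil\log d/\log D\rceil$ levels, and $\log D=\Theta(\log\log N)$. Hence $\sigma(d)\le N^{O(1+\log d/\log\log N)}$. A last application of Theorem 5 handles $\Phi$ and $\varepsilon$. ∎

We do not know whether formulas of size $\mathrm{poly}(n,d)$ are $\frac13$-dense in $\mathrm{Sym}^d$ for all $d$.
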